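\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\VC}{VC}

\begin{document}

\title{A strong Tits alternative for the Cremona group}
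\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $N$ such that, whenever finitely many birational transformations of the plane over a field of characteristic zero generate a group that is not virtually solvable, two words of length at most $N$ in these transformations generate a non abelian free group. The constant does not depend on their degrees. This carries Breuillard's strong Tits alternative from linear groups to the Cremona group, and yields uniform exponential growth and a uniform spectral gap. The height gap theorem is replaced by a degree gap, valid over every field. The alternative itself, unlike its linear model, fails over every infinite field of positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Cr(K)$ be the Cremona group of a field $K$, that is, the group of birational transformations of $\PP^2_K$. Our main result is the following.

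\begin{theorem}\label{main}
There is an absolute constant $N\in\N$ with the following property. Let $K$ be a field of characteristic zero and let $F\subset\Cr(K)$ be a finite symmetric set containing $1$. If $\langle F\rangle$ is not virtually solvable, then $F^N$ contains a free pair.
\end{theorem}

Here $F^N$ is the set of products of $N$ elements of $F$, and a \emph{free pair} is a basis of a free subgroup of rank two.

For linear groups, the alternative of Tits \cite{Tits} was made uniform in the generating set by Eskin--Mozes--Oh \cite{EMO} (for free semigroups) and by Breuillard--Gelander \cite{BG}. Breuillard \cite{Br} then proved the analogue of Theorem \ref{main} for $GL_d(K)$, over any field, with a constant $N(d)$ that necessarily tends to infinity with $d$. See \cite{BB1,BB2} for recent developments. There are also uniform versions for a given hyperbolic group \cite{Ko} and for a given mapping class group \cite{Ma1}. In birational geometry, the qualitative alternative is due to Lamy \cite{La} for polynomial automorphisms of the plane, to Cantat \cite{Ca} for finitely generated subgroups of $\Cr(\C)$, and to Urech \cite{Ur} for all subgroups. These theorems give no bound on the length of the free generators. To our knowledge, even a lower bound for the growth rate, valid for all non virtually solvable subgroups of $\Cr(\C)$, was not known.

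The point of Theorem \ref{main} is that nothing is assumed about the degrees of the elements of $F$. The sets $F$ therefore do not range over a variety of finite dimension, as $k$-tuples of $d\times d$ matrices do. Even for a group of automorphisms of a rational surface $Y$, the natural linear representation is on $\Pic(Y)$, whose rank is unbounded.

Breuillard's theorem rests on his height gap theorem \cite{HG}. Its place is taken here by a gap for the dynamical degree $\lambda(g)=\lim \deg(g^n)^{1/n}$.

\begin{theorem}[Degree gap]\label{gap}
There is an absolute constant $N_0\in\N$ such that, for any field $K$ and any finite symmetric set $F\subset\Cr(K)$ containing $1$, either $\lambda(g)=1$ for all $g\in\langle F\rangle$, or $\lambda(g)\geq2$ for some $g\in F^{N_0}$.
\end{theorem}

For a cyclic group this is the gap property of Blanc and Cantat \cite{BC}. The new feature is that the short words detect whether \emph{any} element of the group has $\lambda>1$. This can be compared with Mangahas' short pseudo-Anosov words \cite{Ma2}.

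Although Theorem \ref{gap} and the linear theorem hold in all characteristics, Theorem \ref{main} does not.

\begin{theorem}\label{charp}
Let $K$ be an infinite field of positive characteristic and let $n\in\N$. There are two polynomial automorphisms $a,g$ of $\mathbb{A}^2_K$ such that $\langle a,g\rangle$ contains a free pair, but $\{1,a^{\pm1},g^{\pm1}\}^n$ does not.
\end{theorem}

\medskip
\textit{About the proof.}

Following Manin and Cantat, we let $\Cr(K)$ act on an infinite dimensional hyperbolic space $\HH$, built on an integral lattice $\cZ$. The translation length of $g$ is $\log\lambda(g)$. There are three steps.

The first step is arithmetic and proves Theorem \ref{gap}. If no short word has large translation length, a theorem of Breuillard and Fujiwara \cite{BF} gives a point that all short words move a bounded distance. We show that, modulo the infinite Weyl group of $\cZ$, the relevant part of $\HH$ consists of a bounded piece and two cusps. In a cusp, $F$ fixes an isotropic class. In the bounded piece, the sunflower lemma produces a fixed class of positive square. The use of the infinite Weyl group and of Noether's inequalities comes from \cite{BC}, where a single transformation is treated.

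The second step deals with groups fixing a class of $\cZ$. The main case is the Jonqui\`eres group $PGL_2(\C(x))\rtimes PGL_2(\C)$. It is an extension of linear groups, but the strong alternative does not pass formally to extensions, because the normal subgroup need not be generated by short words.

In the third step we have a short loxodromic element $g$ and its conjugates $h=sgs^{-1}$, $s\in F$. If bounded powers of $g$ and $h$ do not play ping-pong, their axes stay close for a long time. The first step then acts as a Margulis lemma, and places many conjugates of $g^{-1}h$ in one algebraic subgroup. We show that the resulting chain of subgroups stabilizes after a bounded number of steps. For a fixed $g$, elements almost preserving a long piece of its axis were studied by Cantat and Lamy \cite{CL}.

\medskip
\textit{Consequences.}

As in \cite{Br}, uniform freeness gives uniform non-amenability.

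\begin{corollary}[Growth gap and spectral gap]\label{growth}
There is an absolute $\varepsilon>0$ with the following property. Let $K$ have characteristic zero and let $F\subset\Cr(K)$ be a finite set containing $1$ such that $\Gamma=\langle F\rangle$ is not virtually solvable. Then:
\begin{enumerate}
\item for every $f\in\ell^2(\Gamma)$ there is $s\in F$ with $\|sf-f\|^2\geq2\varepsilon\|f\|^2$;
\item $|FA|\geq(1+\varepsilon)|A|$ for every finite $A\subset\Gamma$, and in particular $|F^n|\geq(1+\varepsilon)^n$ for all $n$;
\item if $F$ is symmetric, the random walk on $\Gamma$ with steps uniform in $F$ has spectral radius at most $1-\varepsilon/|F|$.
\end{enumerate}
\end{corollary}

\begin{corollary}[Gap for degree growth]\label{joint}
For any field $K$ and any finite symmetric $F\subset\Cr(K)$ containing $1$, the number $\lim_n\max_{g\in F^n}\deg(g)^{1/n}$ is either $1$ or at least $2^{1/N_0}$.
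\end{corollary}

\begin{corollary}[Other surfaces]\label{surfaces}
The conclusion of Theorem \ref{main} holds in $\Bir(X)$ for every complex projective surface $X$. The constant is absolute, unless $X$ is birationally ruled over a curve of genus at least $2$, in which case it depends only on that genus.
\end{corollary}

\begin{remark}
We use the linear theorem of \cite{Br}, in dimension at most $8$, and do not reprove it. The constant $N_0$ is effective, while $N$ involves one compactness argument (Lemma \ref{finitechain}). We say nothing about Cremona groups of higher rank. The conjectures on girth and on Diophantine pairs recalled in \cite{Br}, and uniform expansion at all primes \cite{BB2}, are not settled here either.
\end{remark}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Linear groups and the Picard--Manin space}

This section collects known results.

\subsection{Linear groups}

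We say that a group $G$ satisfies the \emph{strong alternative with constant $N$} if, for every finite symmetric $F\subset G$ containing $1$, either $\langle F\rangle$ is virtually solvable or $F^N$ contains a free pair.

\begin{theorem}[Breuillard {\cite[Theorem 1.1]{Br}}]\label{linear}
For every $d$ there is $N(d)$ such that $GL_d(K)$ satisfies the strong alternative with constant $N(d)$ for every field $K$.
\end{theorem}

\begin{lemma}\label{perm}
(a) If there is a homomorphism $G\to GL_d(K)$ with virtually solvable kernel, then $G$ satisfies the strong alternative with constant $N(d)$.

(b) If a subgroup $G_0$ of index at most $k$ in $G$ satisfies the strong alternative with constant $N$, then $G$ does with constant $(2k+1)N$.
\end{lemma}

\begin{proof}
For (a), note that free pairs lift and that the class of virtually solvable groups is closed under extensions. For (b), note that $F^{2k+1}\cap G_0$ generates $\langle F\rangle\cap G_0$, by Schreier's lemma.
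\end{proof}

\subsection{The Picard--Manin space}

We refer to \cite{Ca,BC}. Let $K$ be algebraically closed, and let $\cB$ be the set of points of $\PP^2_K$, infinitely near points included. The direct limit of the Picard groups of all blow-ups of $\PP^2_K$ is the lattice
\[
\cZ=\Z\ell\oplus\bigoplus_{p\in\cB}\Z e_p ,
\]
where $\ell$ is the class of a line. This basis is orthogonal for the intersection form, with $\ell^2=1$ and $e_p^2=-1$. For every smooth projective surface $Y$ with a birational map to $\PP^2_K$, the group $\Pic(Y)$ embeds in $\cZ$. The \emph{degree} of $u=d\ell-\sum m_pe_p$ is $d=u\cdot\ell$, and its \emph{support} is $\{p:m_p\neq0\}$. The group $\Cr(K)$ acts on $\cZ$ by isometries, and $\deg g=g\ell\cdot\ell$.

Let $\HH$ be the set of real vectors $u$ with square summable coordinates, $u^2=1$ and $u\cdot\ell>0$. It is a complete real hyperbolic space, with $\cosh\dist(u,u')=u\cdot u'$. We write $\tau(g)=\lim\frac1n\dist(\ell,g^n\ell)$ for the translation length of an isometry. Thus $\tau(g)=\log\lambda(g)$ on $\Cr(K)$. If $\tau(g)>0$, then $g$ is \emph{loxodromic}. Its set of minimal displacement is then a geodesic line, the \emph{axis}. Its only invariant isotropic lines correspond to the two ends of the axis, and the eigenvalues there are $e^{\pm\tau(g)}$.

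A \emph{positive class} is an element $v\in\cZ$ with $v^2\geq0$ and $v\cdot\ell>0$. By the above, \emph{a loxodromic isometry fixes no positive class}. Two positive classes have intersection number at least $1$, unless they are isotropic and proportional. Note also that if an automorphism of $\cZ$ sends $v$ to a positive multiple of $v$, then it fixes $v$.

\subsection{The Weyl group and minimal displacement}

Let $W$ be the group of isometries of $\cZ$ generated by all permutations of the $e_p$ and by the reflection $u\mapsto u+(u\cdot\alpha_0)\alpha_0$, where $\alpha_0=\ell-e_1-e_2-e_3$ for three distinct indices. By the Noether--Castelnuovo theorem, $\Cr(K)$ acts through a subgroup of $W$ (see \cite{BC}). The group $W$ acts on $\HH$ and preserves the linear form
\[
\omega\Big(d\ell-\sum m_pe_p\Big)=3d-\sum m_p
\]
on $\cZ\otimes\mathbb{R}$. We put $\deg w=w\ell\cdot\ell$ for $w\in W$.

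It is classical that $w\ell\cdot e_p\geq0$ for all $w\in W$ and $p\in\cB$. Indeed, one may assume that $w$ lies in the Coxeter group with simple roots $\alpha_0$ and $\alpha_i=e_i-e_{i+1}$, $1\leq i<n$, where $n\geq4$ and $p$ has the index $n$. Since $\ell\cdot\alpha_i\geq0$ for all $i$, the vector $w\ell-\ell$ is a non-negative combination of the $\alpha_i$, and each $\alpha_i\cdot e_n$ is non-negative. Hence
\[
\cC=\{u\in\HH\cap(\cZ\otimes\mathbb{R}) :\ \omega(u)\geq0,\ u\cdot we_p\geq0\text{ for all }w\in W,\ p\in\cB\}
\]
contains $\ell$. It is a convex $W$-invariant subset of $\HH$, and its points have finite support.

\begin{lemma}\label{bochi}
There is an absolute constant $\Delta$ with the following property. Let $S\subset W$ be a finite symmetric set containing $1$, and suppose that $\tau\leq1$ on $S^2$. Then there is $u\in\cC$ with $\dist(u,su)\leq\Delta$ for all $s\in S$.
\end{lemma}

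\begin{proof}
Breuillard and Fujiwara \cite[Theorem 1.4]{BF} show that a finite set $S\ni1$ of isometries of a geodesic $\delta$-hyperbolic space satisfies
\[
\inf_u\max_{s\in S}\dist(u,su)\leq\max_{g\in S^2}\tau(g)+c\delta,
\]
with $c$ absolute. Apply this in $\HH$. The projection onto the closure of $\cC$ is $1$-Lipschitz and $W$-equivariant, so the infimum can be taken over $\cC$.
\end{proof}

\section{Reduction theory and the Degree gap}

In this section the characteristic is arbitrary. We first show that $\cC$ modulo $W$ has a bounded part and two cusps.

\begin{lemma}\label{cusps}
For every $\eta>0$ there is $D\geq1$ such that every $u\in\cC$ satisfies one of the following.
\begin{enumerate}
\item $u\cdot w\ell\leq D$ for some $w\in W$.
\item $u\cdot f\leq\eta$ for some positive class $f$ with $f^2=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finite set $I\subset\cB$ with at least nine elements that contains the support of $u$. Let $W_I\leq W$ be generated by the permutations of $I$ and the reflections with indices in $I$. The orbit $W_I\ell$ consists of lattice points of a finite dimensional hyperboloid, so $u\cdot w\ell$ attains a minimum on $W_I$. The statement is $W$-invariant, so we may assume that the minimum is attained at $w=1$. Write $u=d\ell-\sum m_ie_i$ with $m_1\geq m_2\geq\dots\geq0$. By minimality,
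\[
c:=u\cdot\alpha_0=d-m_1-m_2-m_3\geq0 .
\]
Put $m=m_3$. Expanding the right-hand side and using $u^2=1$, one checks that
\begin{equation}\label{noether}
\begin{split}
1={}&dc+(m_1-m)(d-m_1)+(m_2-m)(d-m_2)\\
&+\sum_{i\geq4}m_i(m-m_i)+m\,\omega(u).
\end{split}
\end{equation}
All the terms are non-negative, so each of them is at most $1$.

If $d-m_1\leq\eta$, then (2) holds with $f=\ell-e_1$. Assume that $d-m_1>\eta$, and that $d$ is large in terms of $\eta$, since otherwise (1) holds. As $m_2\leq d/2$, we get from \eqref{noether}
\[
c\leq1/d,\qquad m_2-m\leq2/d,\qquad m_1-m\leq1/\eta .
\]
Since $d-3m=c+(m_1-m)+(m_2-m)$, it follows that $m\geq d/4$. Then $d-m_1\geq2m\geq d/2$, and a second use of \eqref{noether} gives
\[
m_1-m\leq2/d,\qquad 0\leq d-3m\leq5/d,\qquad \omega(u)\leq4/d .
\]
Let $n$ be the number of indices with $m_i\geq m/2$. For $i\geq4$ we have $\min(m_i,m-m_i)\leq\frac2m m_i(m-m_i)$. Therefore
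\[
\sum_{i\leq n}|m_i-m|+\sum_{i>n}m_i\leq\frac4d+\frac2m\leq\frac{12}d .
\]
So $\sum m_i$ is within $12/d$ of $nm$. It also equals $3d-\omega(u)$, which is within $19/d$ of $9m$. As $m\geq d/4$ and $d$ is large, $n=9$. The isotropic class $f=3\ell-e_1-\dots-e_9$ now satisfies
\[
u\cdot f=\omega(u)+\sum_{i>9}m_i\leq16/d\leq\eta.\qedhere
\]
\end{proof}

The next lemma handles the bounded part. The set $F$ is allowed to be infinite.

\begin{lemma}\label{sunflower}
For every integer $D\geq2$ there is $n=n(D)\geq1$ with the following property. Let $F\subset W$ be a symmetric set containing $1$, with $\deg g\leq D$ for all $g\in F^n$. Then $F$ fixes a positive class $v$ with $v^2>0$.
\end{lemma}

\begin{proof}
Call $v\in\cZ$ \emph{small} if $v^2\geq1$ and $0<v\cdot\ell\leq D$. A small class has fewer than $D^2$ points in its support, and its coordinates are bounded by $D$. By the sunflower lemma of Erd\H{o}s and Rado \cite{ER}, a large enough family of sets of bounded size contains many sets whose pairwise intersections all coincide. Apply this to the supports, and then apply the pigeonhole principle to the degree and to the coordinates on the common intersection. We obtain $M=M(D)$ such that any $M$ distinct small classes include $D^2$ distinct classes of the form
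\begin{equation}\label{petals}
v_i=v'+x_i,\qquad 1\leq i\leq D^2,
\end{equation}
where the $x_i\in\cZ$ have degree $0$, and the supports of $v',x_1,x_2,\dots$ are pairwise disjoint. We take $n=MD^2$.

For $0\leq j\leq n$, call $v$ \emph{$j$-small} if all classes in $F^jv$ are small. By assumption $\ell$ is $n$-small.

\textbf{Claim:} If $v$ is $j$-small, $j\geq M$, and $v$ has an infinite orbit under $\langle F\rangle$, then there is a $(j-M)$-small class $v'$ with $v'^2\geq v^2+1$.

Indeed, the sets $F^iv$ increase strictly as long as they are finite, so $|F^Mv|\geq M$. Thus $F^Mv$ contains classes as in \eqref{petals}. Some $x_i$ is non zero, so $v'^2=v_i^2-x_i^2\geq v^2+1$. Let $g\in F^{j-M}$. The class $g^{-1}\ell$ is small, so its support misses the support of some $x_i$. For this $i$,
\[
gv'\cdot\ell=v'\cdot g^{-1}\ell=v_i\cdot g^{-1}\ell=gv_i\cdot\ell\in(0,D].
\]
This proves the claim.

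A small class has square at most $D^2$. Starting from $\ell$, the claim can therefore be applied fewer than $D^2$ times, and we reach a small class with a finite orbit. The sum of this orbit is the required class.
\end{proof}

\begin{theorem}\label{gapW}
There is an absolute constant $N_0$ such that, for every finite symmetric $F\subset W$ containing $1$, either $F$ fixes a positive class, or $\tau(g)\geq1$ for some $g\in F^{N_0}$.
\end{theorem}

\begin{proof}
Let $\Delta$ be as in Lemma \ref{bochi}. Choose $\eta>0$ with $2e^{\Delta}\eta^2<1$, and let $D$ be given by Lemma \ref{cusps}. Fix an integer $D'\geq2$ with $D'\geq\cosh(\Delta+2\operatorname{arcosh}D)$. Put $n=n(D')$ and $N_0=2n$.

Suppose that $\tau<1$ on $F^{N_0}$. By Lemma \ref{bochi}, there is $u\in\cC$ with $\dist(u,gu)\leq\Delta$ for all $g\in F^n$. We apply Lemma \ref{cusps} to $u$.

In case (1), all elements of $w^{-1}F^nw$ have degree at most $D'$, and Lemma \ref{sunflower} concludes the proof.

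In case (2), let $s\in F$ and $f'=sf$. The Busemann function $\log(u\cdot f)$ is $1$-Lipschitz in $u$, so $u\cdot f'=s^{-1}u\cdot f\leq e^\Delta\eta$. Write $f=(u\cdot f)(u+x)$ and $f'=(u\cdot f')(u+x')$, where $x,x'$ are vectors of square $-1$ in the negative definite space $u^\perp$. Then
\[
f\cdot f'\leq2(u\cdot f)(u\cdot f')\leq2e^\Delta\eta^2<1 .
\]
Hence $f'$ is proportional to $f$, and so $sf=f$.
\end{proof}

Theorem \ref{gap} follows, since we may pass to the algebraic closure of $K$, and since a group fixing a positive class has no loxodromic element. We also obtain a Margulis lemma, although $\HH$ has infinite dimension and the action is not proper.

\begin{corollary}\label{margulis}
If finitely many elements of $W$ each move the same point of $\HH$ by less than $1/N_0$, then they fix a common positive class.
\end{corollary}

\section{Groups fixing a positive class}

From now until the end of Section \ref{secproof}, we work over $\C$ and write $\Cr=\Cr(\C)$. The purpose of this section is the following special case of Theorem \ref{main}.

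\begin{theorem}\label{elem}
A subgroup of $\Cr$ that fixes a positive class satisfies the strong alternative with an absolute constant.
\end{theorem}

\subsection{Birational models}

The next statement is in substance well known (see \cite{Ca}). We give a proof in the form we need.

\begin{proposition}\label{models}
Let $\Gamma\leq\Cr$ fix a positive class $v$. Then one of the following holds.
\begin{enumerate}
\item $\Gamma$ preserves a pencil of rational curves.
\item $\Gamma$ is birationally conjugate to a subgroup of $\Aut(Y)$, for a smooth projective surface $Y$, and its image in $GL(\Pic Y)$ is virtually abelian.
\end{enumerate}
If $v^2>0$, then (2) holds with a finite image.
\end{proposition}

\begin{proof}
The class $v$ is pseudo-effective on any model on which it is defined. The Zariski decomposition commutes with pull-back, so $\Gamma$ fixes the nef part of $v$. This is a rational class, which either equals $v$ or has a larger square. We may thus assume that $v$ is nef. Choose a smooth projective model $Y$ with $v\in\Pic(Y)$ and with minimal Picard number.

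Suppose first that $v^2=0$ and $K_Y\cdot v<0$. As $K_Y$ is not pseudo-effective, $h^2(v)=0$, and Riemann--Roch gives $h^0(v)\geq2$. A moving irreducible component $C$ of a general member of $|v|$ has $C^2\geq0$ and $v\cdot C=0$. By the Hodge index theorem it is proportional to $v$. So $C^2=0$ and $K_Y\cdot C<0$, and $|C|$ is a pencil of rational curves. Its class is fixed by $\Gamma$, and (1) holds.

In all other cases, we claim that every $g\in\Gamma$ is a morphism $Y\to Y$. If not, let $\pi:Y'\to Y$ be a minimal sequence of blow-ups such that $\pi'=g\pi$ is a morphism. The last exceptional curve $E$ is not contracted by $\pi'$. Put $C=\pi'(E)$. Since $\pi'^*v=\pi^*v$, we have $v\cdot C=0$. Moreover $K_Y\cdot C\leq K_{Y'}\cdot E=-1$. If $C^2<0$, then $C$ is a $(-1)$-curve and $v$ descends to its contraction, against minimality. If $C^2\geq0$, the Hodge index theorem shows that $v$ is isotropic and proportional to $C$, which is the case already treated. So $\Gamma\leq\Aut(Y)$.

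If $v^2>0$, the lattice $v^\perp$ is negative definite, and the image of $\Gamma$ in $GL(\Pic Y)$ is finite. If $v^2=0$, this image acts on the negative definite lattice $v^\perp/(v^\perp\cap\mathbb{Q}v)$ with abelian kernel.
\end{proof}

\begin{lemma}\label{autY}
In case (2) of Proposition \ref{models}, $\Gamma$ satisfies the strong alternative with constant $N(8)$.
\end{lemma}

\begin{proof}
The kernel of $\Aut(Y)\to GL(\Pic Y)$ is a linear algebraic group. Its identity component $\bA$ descends to a minimal model of $Y$, which is $\PP^2$ or a Hirzebruch surface. Hence the quotient $\mathfrak{s}$ of the Lie algebra of $\bA$ by its radical has dimension at most $8$. The group $\Gamma$ acts on $\mathfrak s$ by conjugation. The kernel meets $\bA$ in a solvable group, and $\Gamma/(\Gamma\cap\bA)$ is virtually solvable. Now apply Lemma \ref{perm}(a).
\end{proof}

\subsection{The Jonqui\`eres group}

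By Noether's theorem, a group preserving a pencil of rational curves is conjugate into
\[
J=PGL_2(\C(x))\rtimes PGL_2(\C).
\]
To prove Theorem \ref{elem}, it remains to treat $J$.

Let $L$ be any field of characteristic zero and $P=PGL_2(L)$. Let $F\subset P\rtimes\Aut(L)$ be a finite symmetric set containing $1$, and $\Gamma=\langle F\rangle$. Put
\[
\Lambda_r=\langle g[a,b]g^{-1}: a,b\in F,\ g\in F^r\rangle .
\]
This group is generated by a symmetric subset of $F^{2r+4}$, and $s\Lambda_rs^{-1}\subset\Lambda_{r+1}$ for $s\in F$. The union of the $\Lambda_r$ is the derived group $\Gamma'$.

\begin{lemma}\label{twopoints}
Let $M_0\leq M_1\leq M_2$ be virtually solvable subgroups of $P$, with $sM_js^{-1}\subset M_{j+1}$ for $s\in F$ and $j=0,1$. If $M_0$ has more than $60$ elements, then $\Gamma\cap P$ is solvable.
\end{lemma}

\begin{proof}
Let $\Sigma_j$ be the set of points of $\PP^1(\overline L)$ whose $M_j$-orbit has at most two elements. It is not empty, because $M_j$ lies in a Borel subgroup or in the normalizer of a torus. It has at most two points, because otherwise $|M_j|\leq8$. As $\Sigma_0\supset\Sigma_1\supset\Sigma_2$, we have $\Sigma_j=\Sigma_{j+1}$ for some $j$. For $s\in F$, let $\tilde s$ be any transformation of $\PP^1(\overline L)$ obtained by extending the field automorphism of $s$ to $\overline L$. Then $\Sigma_{j+1}\subset\tilde s\Sigma_j$, so $\tilde s$ preserves $\Sigma_j$. The group generated by all these $\tilde s$ contains $\Gamma\cap P$, which therefore preserves a set of one or two points.
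\end{proof}

\begin{proposition}\label{abelianbase}
If $Q\leq\Aut(L)$ is abelian, then $P\rtimes Q$ satisfies the strong alternative with constant $N_1=20N(3)$.
\end{proposition}

\begin{proof}
Suppose that $F\subset P\rtimes Q$ and that $F^{N_1}$ contains no free pair. The groups $\Lambda_r$ lie in $P\leq GL_3(L)$, so $\Lambda_8$ is virtually solvable by Theorem \ref{linear}. If $|\Lambda_6|>60$, then $\Gamma\cap P$ is solvable by Lemma \ref{twopoints}. Otherwise, since $2^6>60$, we have $\Lambda_r=\Lambda_{r+1}$ for some $r<6$. Then $\Lambda_r$ is normal in $\Gamma$, and $\Gamma'=\Lambda_r$ is finite. In both cases $\Gamma$ is virtually solvable.
\end{proof}

\begin{proposition}\label{jonq}
The group $J$ satisfies the strong alternative.
\end{proposition}

\begin{proof}
Here $L=\C(x)$. By Theorem \ref{linear}, we may assume that the image of $\Gamma$ in $PGL_2(\C)$ is virtually solvable. This image then has a subgroup of index at most $60$ that fixes a point of $\PP^1$. By Lemma \ref{perm}(b), we may assume that $\Gamma$ acts on $x$ by affine maps. We suppose that $F^{16N_1}$ contains no free pair, and we show that $\Gamma$ is virtually solvable.

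Let $J_0=P\rtimes\C$ be the subgroup of $J$ acting on $x$ by translations. It is normalized by $\Gamma$ and contains every $\Lambda_r$. By Proposition \ref{abelianbase}, $\Lambda_6$ is virtually solvable. By the same proposition, we may assume that $\Lambda_0\not\subset P$. Then every finite index subgroup of $\Lambda_r$ induces a non trivial translation of $x$, and so its field of invariants in $L$ is $\C$.

The group $J$ acts on $\mathfrak{sl}_2(L)$, by conjugation and by substitution in $x$. This action is $\C$-linear and $L$-semilinear. Let $V_r$ be the complex vector space of vectors with a finite $\Lambda_r$-orbit. Vectors of $V_r$ that are independent over $\C$ are independent over $L$. Indeed, take a shortest relation between them, with one coefficient equal to $1$. Its coefficients are invariant under a finite index subgroup of $\Lambda_r$, hence constant. So $\dim_\C V_r\leq3$. As $V_{r+1}\subset sV_r$ for all $s\in F$, there is $r\leq3$ such that $V_r=V_{r+1}$, and this space is $\Gamma$-invariant. We fix such an $r$.

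\textit{Case 1: $\dim V_r=3$.} The kernel of $\Gamma\to GL(V_r)$ meets $P$ trivially, so it is solvable. We conclude by Lemma \ref{perm}(a).

\textit{Case 2: $\dim V_r\in\{1,2\}$.} The group $\Gamma\cap P$ preserves the $L$-span of $V_r$, a proper non zero subspace of $\mathfrak{sl}_2(L)$. So it is not Zariski dense in $PGL_2$. It is therefore virtually solvable, and so is $\Gamma$.

\textit{Case 3: $V_r=0$.} If $\Lambda_{r+1}\cap P$ is infinite, we conclude by Lemma \ref{twopoints}, applied to $M_j=\Lambda_{r+1+j}\cap P$. Assume that it is finite. For $\Lambda\leq J_0$, let $\VC(\Lambda)$ be the group of elements of $J_0$ that have finitely many conjugates under $\Lambda$. Put $A=\VC(\Lambda_r)\cap P$.

If an element of $A$ is represented by a matrix $a$ with $\tr a\neq0$, then $a/\tr a-\frac12$ lies in $V_r$, and so $a$ is scalar. Thus all non trivial elements of $A$ are involutions, and $|A|\leq4$.

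Since $J_0/P$ is abelian, the derived group of $\Lambda_{r+1}$ is finite, so $\Lambda_{r+1}\subset\VC(\Lambda_r)$. For the same reason, the derived group of $\VC(\Lambda_r)$ lies in $A$, so $\VC(\Lambda_r)$ has finite conjugacy classes. These two facts give, for every $s\in F$,
\[
\VC(\Lambda_r)\subset\VC(\Lambda_{r+1})\subset\VC(s\Lambda_rs^{-1})=s\VC(\Lambda_r)s^{-1}.
\]
So $\Gamma$ normalizes $\VC(\Lambda_r)$. Hence $\Gamma'\subset\VC(\Lambda_r)$ and $\Gamma''\subset A$, and $\Gamma$ is virtually solvable.
\end{proof}

This completes the proof of Theorem \ref{elem}.

\section{Ping-Pong}

We need a quantitative form of the usual ping-pong for two loxodromic isometries. What matters is that $M$ below does not depend on the translation length.

\begin{lemma}\label{pingpong}
Given $\varepsilon>0$ and $R\in\N$, there is $M\in\N$ with the following property. Let $g,h$ be isometries of $\HH$ with $\tau(g)=\tau(h)\geq1$, and suppose that $g^M,h^M$ is not a free pair. Then, after possibly replacing $h$ by $h^{-1}$, some point of $\HH$ is moved by at most $\varepsilon$ by each of the isometries
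\[
g^j(g^{-1}h)g^{-j},\qquad 0\leq j\leq R .
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the common translation length, and $T=(R+1)\tau$. Let $\alpha,\beta$ be the axes of $g,h$, and let $\pi_\alpha,\pi_\beta$ be the nearest point projections. We use two standard properties of lines in hyperbolic space. The first comes from the thinness of triangles, and the second from the exponential convergence of geodesics.
\begin{itemize}
\item[(a)] There is an absolute constant $C$ such that the sets
\begin{align*}
X_g&=\{u:\dist(\pi_\alpha u,\pi_\alpha(\beta))>C\},\\
X_h&=\{u:\dist(\pi_\beta u,\pi_\beta(\alpha))>C\}
\end{align*}
are disjoint.
\item[(b)] There is $C'=C'(\varepsilon)$ such that, if $\pi_\alpha(\beta)$ or $\pi_\beta(\alpha)$ has diameter larger than $T+C'$, then the two lines have unit speed parametrizations with $\dist(\alpha(t),\beta(t))\leq\varepsilon/2$ for $0\leq t\leq T$.
\end{itemize}
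Take $M>R+1+C'+2C$, so that $M\tau>T+C'+2C$. Suppose that both diameters are at most $T+C'$. Then $X_g$ and $X_h$ are not empty. Every non zero power of $g^M$ sends the complement of $X_g$ into $X_g$, and likewise for $h$. By (a) and the ping-pong lemma, $g^M,h^M$ is a free pair, contrary to the assumption.

So (b) applies. Reversing both parametrizations and inverting $h$ if necessary, we have $g\alpha(t)=\alpha(t+\tau)$ and $h\beta(t)=\beta(t+\tau)$. For $0\leq t\leq R\tau$, both $h\alpha(t)$ and $g\alpha(t)$ are within $\varepsilon/2$ of $\beta(t+\tau)$. Hence $g^{-1}h$ moves $\alpha(t)$ by at most $\varepsilon$. The point $\alpha(R\tau)$ has the required property.
\end{proof}

\section{Chains of conjugates and proof of Theorem \ref{main}}\label{secproof}

\subsection{Algebraic subgroups}

A subgroup of $\Cr$ is \emph{bounded} if its elements have bounded degree, or equivalently if it fixes a point of $\HH$. It is \emph{algebraic} if it is birationally conjugate to a linear algebraic group of automorphisms of a smooth projective surface $Y$. By Lemma \ref{sunflower} and Proposition \ref{models}, or by Weil's regularization theorem, every bounded subgroup $\Lambda$ lies in an algebraic one.

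The Zariski closure of $\Lambda$ does not depend on $Y$. Indeed, given a second model $Y'$, the closure of $\Lambda$ in $\Aut(Y)\times\Aut(Y')$ preserves the graph of the birational map between $Y$ and $Y'$, so it projects isomorphically onto both closures. In particular, the Lie algebra of an algebraic subgroup is a well defined space of rational vector fields.

\begin{lemma}\label{dim8}
Let $g\in\Cr$ be loxodromic, and let $\bA\leq\bB$ be connected algebraic subgroups with $g\bA g^{-1}\leq\bB$. Then $\dim\bA\leq8$.
\end{lemma}

\begin{proof}
Suppose not. The group $\bB$ acts on a minimal rational surface, which is a Hirzebruch surface because $\dim\bB>8$. In the Lie algebra of $\bB$, the vector fields tangent to the ruling form a subspace $\mathfrak v$ of codimension at most $3$. Let $\mathfrak v_0$ be its intersection with the Lie algebra of $\bA$. Then $\dim\mathfrak v_0\geq6$, so $g_*\mathfrak v_0\cap\mathfrak v\neq0$. Thus $g$ sends a non zero vector field tangent to the ruling to another such field. So $g$ preserves the ruling and fixes the class of a fibre. This is impossible for a loxodromic element.
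\end{proof}

Let $\TT=(\C^*)^2$ be the diagonal torus, on which $GL_2(\Z)$ acts by monomial maps. We use the following theorem of Cantat.

\begin{theorem}[{\cite[Appendix]{DP}}]\label{toric}
If a subgroup of $\Cr$ contains a loxodromic element and has an infinite bounded normal subgroup, then it is conjugate to a subgroup of $\TT\rtimes GL_2(\Z)$.
\end{theorem}

\begin{lemma}\label{unique}
A loxodromic element $g\in\Cr$ normalizes at most one non trivial connected algebraic subgroup.
\end{lemma}

\begin{proof}
Let $\bA$ be such a subgroup. Its fixed set in $\HH$ is non-empty, closed, convex and $g$-invariant, so it contains the axis of $g$. Hence all such subgroups together generate a bounded group, which is normalized by $g$. By Theorem \ref{toric}, after one conjugation, all of them lie in $\TT\rtimes GL_2(\Z)$. As $\bA$ has no proper subgroup of finite index and $GL_2(\Z)$ is residually finite, $\bA\leq\TT$. If $\dim\bA=1$, then $g$ preserves the fibration $\TT\to\TT/\bA$ and fixes a positive class, which is impossible. So $\bA=\TT$.
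\end{proof}

\subsection{Finite subgroups}

Finite subgroups of $\Cr$ form chains of unbounded length. We show that chains generated by the successive conjugates of one element are nevertheless short. This is what fails in Theorem \ref{charp}. The \emph{rank} of a finite abelian group is its minimal number of generators.

\begin{theorem}[Serre {\cite[Theorem 5.3]{Se}}]\label{serre}
There is an absolute constant $I_0$ such that every finite subgroup of $\Cr$ has an abelian subgroup of rank at most $2$ and index at most $I_0$.
\end{theorem}

\begin{lemma}\label{abelianchain}
Let $g$ be an element and $E$ a subset of some group, and put $A_j=\langle g^iEg^{-i}:0\leq i\leq j\rangle$. Let $r\geq1$. If $A_r$ is finite abelian of rank at most $r$, then it is normalized by $g$.
\end{lemma}

\begin{proof}
Treating each primary component separately, we may assume that $A_r$ is a $p$-group. We write it additively. For $j\leq r$, write
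\[
A_j\simeq\bigoplus_{i=1}^r\Z/p^{a_i(j)}\Z,\qquad a_1(j)\geq\dots\geq a_r(j)\geq0 .
\]
Each $a_i(j)$ is non-decreasing in $j$. We show by induction on $i$ that $a_i(i-1)=a_i(r)$. For $i=1$ this holds because all the $A_j$ have the same exponent as $A_0$.

Suppose that it holds for all $i\leq m$, where $m<r$, and put $a=a_{m+1}(m)$. The groups $p^aA_{m-1}$ and $p^aA_m$ both have order $\prod_{i\leq m}p^{a_i(r)-a}$, so they coincide. Since $gA_{m-1}g^{-1}\subset A_m$, this common group is normalized by $g$. It contains $p^aA_0$, hence it equals $p^aA_r$. So $p^aA_r$ has rank at most $m$, which means that $a_{m+1}(r)\leq a$. This completes the induction.

It follows that $A_{r-1}=A_r$, and so $gA_rg^{-1}=gA_{r-1}g^{-1}\subset A_r$.
\end{proof}

\begin{lemma}\label{finitechain}
There is an absolute constant $R_0$ such that, for all $g,k\in\Cr$, if $\langle g^jkg^{-j}:0\leq j\leq R_0\rangle$ is finite, then $\langle g^jkg^{-j}:j\in\Z\rangle$ is finite.
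\end{lemma}

\begin{proof}
Suppose not. Then for every $n$ there are $g_n,k_n$ such that
\[
G_n=\langle g_n^jk_ng_n^{-j}:|j|\leq n\rangle
\]
is finite, while $k_n$ lies in no finite group normalized by $g_n$. By Theorem \ref{serre}, the abelian subgroups of $G_n$ have rank at most some absolute constant $r$.

Let $g=(g_n)$ and $k=(k_n)$ in an ultrapower of $\Cr$ along a non-principal ultrafilter, and let $\Lambda=\langle g^jkg^{-j}:j\in\Z\rangle$. This group lies in the ultraproduct of the $G_n$, so it is virtually abelian. It therefore has a characteristic abelian subgroup $A$ of finite index, for instance the centre of the union of its finite conjugacy classes.

The group $A\langle g\rangle$ has finite index in $\langle g,k\rangle$, so it is generated by $g$ and a finite set $E\subset A$. We include in $E$ a generator of $A\cap\langle g\rangle$. Then $A$ is generated by the sets $g^jEg^{-j}$, $j\in\Z$. Let $U\ni1$ be a set of representatives for $\Lambda/A$.

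Write the elements of $E$ and $U$ as words in the $g^jkg^{-j}$, and let $E_n,U_n$ be the values of these words at $(g_n,k_n)$. For almost all $n$, the group
\[
A^{(n)}=\langle g_n^jE_ng_n^{-j}:0\leq j\leq r\rangle
\]
is an abelian subgroup of $G_n$. By Lemma \ref{abelianchain}, it is normalized by $g_n$. Hence each given element of $A$ has its $n$-th coordinate in $A^{(n)}$ for almost all $n$. Now the inclusions
\[
ug^jEg^{-j}u^{-1}\subset A\quad(u\in U,\ 0\leq j\leq r),\qquad UU\cup gUg^{-1}\cup\{k\}\subset AU
\]
involve only finitely many elements of $A$. So they hold at almost every index $n$, with $A^{(n)}$ in place of $A$. For such $n$, the finite set $A^{(n)}U_n$ is closed under products, so it is a group. It contains $k_n$ and is normalized by $g_n$. This is a contradiction.
\end{proof}

\subsection{Pairs of loxodromic elements}

\begin{proposition}\label{pairs}
There is an absolute constant $M$ such that any $g,h\in\Cr$ with $\tau(g)=\tau(h)\geq1$ satisfy one of the following.
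\begin{enumerate}
\item $g^M,h^M$ is a free pair.
\item Some non zero power of $h$ is a power of $g$.
\item Some non trivial connected algebraic subgroup is normalized by both $g$ and $h$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $R=R_0+10$, and let $M$ be given by Lemma \ref{pingpong} for this $R$ and for $\varepsilon=1/(2N_0)$. Suppose that (1) fails, and invert $h$ if that lemma requires it. Put $k=g^{-1}h$ and
\[
G_r=\langle g^jkg^{-j}:0\leq j\leq r\rangle .
\]
By Lemma \ref{pingpong} and Corollary \ref{margulis}, $G_R$ fixes a positive class $v$. Then $G_{R-1}$ fixes both $v$ and $g^{-1}v$. These classes are not proportional, because $g$ is loxodromic. So $v+g^{-1}v$ has positive square, and $G_{R-1}$ is bounded.

If $G_{R_0}$ is finite, then by Lemma \ref{finitechain} the cyclic group $\langle g\rangle$ has finite index in $\langle g,k\rangle=\langle g,h\rangle$, and (2) holds.

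Otherwise, for $R_0\leq r\leq R_0+9$, let $\bA_r$ be the identity component of the Zariski closure of $G_r$. These groups are non trivial. For $r\leq R_0+8$, the group $\bA_{r+1}$ contains both $\bA_r$ and $g\bA_rg^{-1}$, so $1\leq\dim\bA_r\leq8$ by Lemma \ref{dim8}. Hence $\bA_r=\bA_{r+1}$ for some $r$, and $g$ normalizes $\bA_r$. So does $k$, since it lies in $G_r$. Thus (3) holds.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

The elements of $F$ are defined over a finitely generated field, which embeds in $\C$. So we may assume that $K=\C$. Let $\Gamma=\langle F\rangle$. By Theorems \ref{gapW} and \ref{elem}, we may assume that some $g\in F^{N_0}$ has $\tau(g)\geq1$.

For each $s\in F$, apply Proposition \ref{pairs} to $g$ and $h_s=sgs^{-1}$. If (1) holds for some $s$, then $F^{MN_0+2}$ contains a free pair and we are done. Assume that every $s$ satisfies (2) or (3).

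\textit{Case 1: $g$ normalizes a non trivial connected algebraic subgroup $\bA$.} Let $s\in F$. Some non zero power of $h_s$ normalizes $\bA$. This is clear under (2), and under (3) it follows from Lemma \ref{unique}. This power also normalizes $s\bA s^{-1}$, so $s\bA s^{-1}=\bA$ by Lemma \ref{unique}. Thus $\Gamma$ normalizes $\bA$. By Theorem \ref{toric}, applied to $\Gamma\bA$, the group $\Gamma$ is conjugate into $\TT\rtimes GL_2(\Z)$. By Lemma \ref{perm}(a), either $\Gamma$ is virtually solvable or $F^{N(2)}$ contains a free pair.

\textit{Case 2: $g$ normalizes no such subgroup.} Then every $s$ satisfies (2), so $\Gamma$ preserves the axis of $g$. The kernel of the action on the axis is a bounded normal subgroup. It is finite, since otherwise Theorem \ref{toric} would put us in Case 1. The isometry group of a line is solvable, so $\Gamma$ is virtually solvable.

All the constants involved are absolute, and Theorem \ref{main} is proved. \qed

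\section{Applications and a counterexample}

\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{growth}]
The deduction is the same as in the linear case \cite{Br}. Let $a,b\in(F\cup F^{-1})^N$ be a free pair. The space $\ell^2(\Gamma)$ is a multiple of the regular representation of $\langle a,b\rangle$. By Kesten's computation, $\frac14(a+a^{-1}+b+b^{-1})$ has norm $\sqrt3/2$ on it. As $2-\sqrt3>1/4$, one of $a,b$ moves $f$ by at least $\|f\|/2$. So some $s\in F$ moves $f$ by at least $\|f\|/(2N)$. This is (1), with $\varepsilon=1/(8N^2)$. Taking $f=1_A$ gives (2). Finally, by (1) the spectrum of the Markov operator lies below $1-\varepsilon/|F|$, and it lies above $-1+2/|F|$ because $1\in F$. This gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{joint}]
By Theorem \ref{gap}, it is enough to show that the limit is $1$ when $\tau$ vanishes on $\langle F\rangle$. In that case, Lemma \ref{bochi} gives for each $m$ a point moved by at most $\Delta$ by all of $F^m$. So the logarithm of the limit is at most $\Delta/m$, for every $m$.
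\end{proof}

\begin{proof}[Proof of Corollary \ref{surfaces}]
The rational case is Theorem \ref{main}. If $X$ is birational to $C\times\PP^1$, with $C$ of genus $\gamma\geq1$, then $\Bir(X)=PGL_2(\C(C))\rtimes\Aut(C)$. The group $\Aut(C)$ has an abelian subgroup of index at most $\max(6,84(\gamma-1))$, so Proposition \ref{abelianbase} and Lemma \ref{perm}(b) apply.

In the remaining cases we may take $X$ smooth and minimal, and then $\Bir(X)=\Aut(X)$. The kernel of the action on numerical classes of divisors is a finite extension of an abelian variety. If the Kodaira dimension is $0$, the Picard number is at most $20$, and Lemma \ref{perm}(a) applies. If it is positive, the non zero nef class $K_X$ is fixed. The action on numerical classes then has a virtually abelian image, as in Proposition \ref{models}, and $\Aut(X)$ is virtually solvable.
\end{proof}

\subsection{Positive characteristic}

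We prove Theorem \ref{charp} by approximating a lamplighter group. The idea that groups acting on trees can approximate solvable groups is classical, see for instance \cite{Os}.

Let $p$ be the characteristic of $K$, and $m=16n$. Choose $t\in K$ that is not a root of any non zero polynomial of degree at most $2m+2$ over $\mathbb{F}_p$. Let $V$ be the $\mathbb{F}_p$-span of the $t^j$ with $|j|\leq m$, so that $t^{\pm(m+1)}\notin V$. The polynomial $Q(x)=\prod_{v\in V}(x-v)$ is additive. Put
\[
\theta_c(x,y)=(x+c,y),\quad b(x,y)=(tx+ty,y),\quad \varphi(x,y)=(x,y+Q(x)^{p+1}),
\]
and let $a=\theta_1$ and $g=b\varphi$. We have $b\theta_cb^{-1}=\theta_{tc}$, and
\[
\varphi^{\pm1}\theta_c\varphi^{\mp1}(x,y)=\big(x+c,\ y\pm(Q(c)Q(x)^p+Q(c)^pQ(x)+Q(c)^{p+1})\big).
\]
This map equals $\theta_c$ if $c\in V$, and it is not affine otherwise. Consequently
\begin{equation}\label{lamp}
g^jag^{-j}=\theta_{t^j}=b^jab^{-j}\qquad\text{for }-m\leq j\leq m+1,
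\end{equation}
while $g^jag^{-j}$ is not affine for $j=m+2$ and for $j=-m-1$.

\textit{There is no short free pair.} Let $w$ be a word of length at most $m$ in the second derived subgroup of the free group on two letters. Then $w(a,g)$ is a product of conjugates $g^ja^{\pm1}g^{-j}$ with $|j|\leq m$. By \eqref{lamp} it equals $w(a,b)$, which is trivial because $\langle a,b\rangle$ is metabelian. Hence any two elements $u,v$ of $\{1,a^{\pm1},g^{\pm1}\}^n$ satisfy the non trivial relation $[[u,v],[u,v^{-1}]]=1$.

\textit{There is a free pair.} By the theorem of Jung and van der Kulk, $\Aut(\mathbb{A}^2_K)$ is the amalgam of the affine group and of the group of maps $(c_1x+c_2,\,c_3y+q(x))$ over their intersection. The map $b$ lies only in the first factor, and $\varphi$ only in the second. So $g$ is hyperbolic on the Bass--Serre tree, and its axis contains the base edge $\sigma$. The element $a$ fixes $\sigma$, but it fixes neither $g^{-m-2}\sigma$ nor $g^{m+1}\sigma$. It therefore fixes neither end of the axis. It also cannot send one end to the other, since it preserves each side of $\sigma$. Thus the axes of $g$ and $aga^{-1}$ have four distinct ends, and large powers of these two elements form a free pair. This proves Theorem \ref{charp}. \qed

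\end{document}
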